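\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Yo}{Y_{\mathrm{orb}}}
\newcommand{\Vol}{\mathrm{Vol}}
\numberwithin{equation}{section}

\begin{document}
\title[Instantons and Yamabe invariants]{Instantons and the Yamabe invariants of weighted projective spaces and self-dual Einstein orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The orbifold Yamabe invariant of every weighted projective plane is computed. It is also proved, using anti-self-dual connections, that a self-dual Einstein four-orbifold with positive scalar curvature and non-constant sectional curvature realizes the Yamabe invariant if and only if it is linearly stable, and that this is decided by a topological index. In particular, Hitchin's orbifold Einstein metrics on $S^4$ realize the Yamabe invariant.
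\end{abstract}
\maketitle

\section{Introduction}

The orbifolds in this article are compact, connected, oriented and four-dimensional. Near a point $x$ they are modeled on $\RR^4/\Gamma_x$ for a finite group $\Gamma_x\subset \mathrm{SO}(4)$, and the singularities need not be isolated. The largest of the orders $|\Gamma_x|$ is denoted by $N$. Metrics, bundles and connections are required to be smooth and equivariant in the local charts. The principal examples are the following.

\begin{definition}
Let $1\le r\le q\le p$ be integers with $\gcd(r,q,p)=1$. The \emph{weighted projective space} $\CP^2_{(r,q,p)}$ is the quotient of $S^5\subset\CC^3$ by the circle acting on $(z_0,z_1,z_2)$ with weights $(r,q,p)$. It is given the complex orientation, and has $N=p$.
\end{definition}

Each of these carries a canonical self-dual K\"ahler metric $g$, the Bochner-K\"ahler metric \cite{Bryant,DG}. Its scalar curvature $R_g$ is everywhere positive exactly when $p<r+q$ \cite[(2.32)]{DG}. In that case $R_g^{-2}g$ is a self-dual Einstein metric of positive scalar curvature \cite{Derdzinski}; see also \cite{GalickiLawson}.

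\subsection{Orbifold Yamabe invariants}
Put $\mathcal E(g)=\Vol(g)^{-1/2}\int_M R_g\,dV_g$, and
\begin{align*}
\Yo(M,[g])=\inf_{\hat g\in[g]}\mathcal E(\hat g),\qquad \Yo(M)=\sup_{[g]}\Yo(M,[g]).
\end{align*}
Concentrating a radial test function at a point with $|\Gamma_x|=N$ gives the estimate of Akutagawa-Botvinnik \cite{AB},
\begin{align}\label{elem}
\Yo(M)\le \frac{8\pi\sqrt6}{\sqrt N}.
\end{align}
The first result determines the invariant for all weights.

\begin{theorem}\label{main}
Let $M=\CP^2_{(r,q,p)}$. Then
\begin{align}\label{formula}
\Yo(M)=
\begin{cases}
\displaystyle 8\pi\sqrt6\,\sqrt{\frac1p-\frac{(r+q-p)^2}{4rqp}} & \text{if } p<r+q,\\[3mm]
\displaystyle \frac{8\pi\sqrt6}{\sqrt p} & \text{if } p\ge r+q.
\end{cases}
\end{align}
If $p<r+q$, the supremum is attained by the Bochner-K\"ahler class, and every conformal class attaining it contains a self-dual Einstein metric.
\end{theorem}

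\begin{remark}
The case of $\CP^2$ is a theorem of LeBrun \cite{LeBrun}, reproved by Gursky-LeBrun \cite{GL}. For pairwise coprime weights the problem was studied by Viaclovsky \cite{V}, who settled the case $p=r+q$. He showed that the first line of \eqref{formula} is a lower bound whenever the radicand is positive, and he obtained the upper bound $4\pi\sqrt2(r+q+p)/\sqrt{rqp}$ by the $\mathrm{Spin}^c$ method of \cite{GL,AB}. By Theorem~\ref{main}, his lower bound is sharp exactly when $p\le r+q$. His upper bound is sharp only for $\CP^2$, as he expected.
\end{remark}

The proof also yields the optimal form of Bishop's volume estimate on these spaces.

\begin{theorem}\label{volume}
Among the metrics on $M=\CP^2_{(r,q,p)}$ with $Ric\ge 3g$, the supremum of the volume is $(\Yo(M)/12)^2$. In particular, it equals $\Vol(S^4)/p$ if and only if $p\ge r+q$.
\end{theorem}

\subsection{Self-dual Einstein metrics}
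The case $p<r+q$ is an instance of a general principle. Two invariants of the oriented orbifold $M$ are needed to state it. The first is the Hitchin-Thorpe number
\begin{align}\label{kappa}
\kappa(M)=\frac1{8\pi^2}\int_M\Big(|W^-|^2+\frac{R^2}{48}-\frac{|E|^2}{4}\Big)dV=\frac{2\chi_{\mathrm{orb}}-3\tau_{\mathrm{orb}}}4=-\frac{p_1(\Lambda^-)}{4}.
\end{align}
Here $E$ is the traceless Ricci tensor, and $\chi_{\mathrm{orb}},\tau_{\mathrm{orb}}$ are the Gauss-Bonnet and signature integrals. The second is the index $d(M)$ of
\begin{align*}
d_A^*\oplus d_A^+:\Omega^1(\Lambda^-)\to\Omega^0(\Lambda^-)\oplus\Omega^+(\Lambda^-),
\end{align*}
where $A$ is any metric connection on the bundle $\Lambda^-$ of anti-self-dual $2$-forms. An Einstein metric is called \emph{linearly stable} if $\nabla^*\nabla-2\mathring R$ is nonnegative on transverse-traceless symmetric $2$-tensors.

\begin{theorem}\label{general}
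Let $(M,g_0)$ be an Einstein orbifold with $R>0$, $W^-\equiv0$ and $W^+\not\equiv0$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\Yo(M)=\Yo(M,[g_0])$;
\item[(b)] $g_0$ is linearly stable;
\item[(c)] $d(M)=0$.
\end{enumerate}
If they hold, then $\Yo(M)=8\pi\sqrt{6\kappa(M)}$, and every conformal class attaining this value contains a self-dual Einstein metric. They hold whenever $[g_0]$ contains a K\"ahler metric of positive scalar curvature compatible with the orientation.
\end{theorem}

Thus for these metrics a condition on the second variation already implies maximality among all conformal classes. Both alternatives occur. For $k\ge2$, let $\mathcal O_k$ denote $S^4$ with orbifold group $\mathbb Z_k$ along the Veronese $\RP^2$. Hitchin \cite{Hitchin} constructed a self-dual Einstein metric with $R>0$ on each $\mathcal O_k$.

\begin{theorem}\label{examples}
Hitchin's metric realizes the Yamabe invariant of $\mathcal O_k$, and
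\begin{align*}
\Yo(\mathcal O_k)=\frac{8\pi\sqrt{3(k+1)}}{k}.
\end{align*}
On the other hand, if $(M,g_0)$ is as in Theorem~\ref{general}, has an effective isometric $T^2$-action, and $b_2(M)\ge2$, then $\Yo(M)>\Yo(M,[g_0])$.
\end{theorem}

Orbifolds of the second kind exist with arbitrarily large $b_2$ \cite{BGMR}.

\begin{remark}
Few positive Einstein metrics are known to realize the Yamabe invariant. Besides round spheres and the K\"ahler examples accessible by \cite{LeBrun,GL,AB}, there are $\RP^3$ \cite{BN} and the three-dimensional space forms treated in the recent preprints \cite{Loren,MWYZ}. To the author's knowledge, Theorems~\ref{main} and~\ref{examples} give the first examples which are neither locally K\"ahler nor of constant curvature.
\end{remark}

The upper bounds follow the pattern of \cite{GL}, in which a harmonic spinor produces a conformal factor. Here the $\mathrm{Spin}^c$ connection is replaced by an anti-self-dual connection, or \emph{instanton}, on $\Lambda^-$. The Einstein metric supplies one instanton \cite{AHS}, and a degree argument then supplies one for every conformal class. On $\CP^2$ this degree is a familiar Donaldson invariant \cite{Kotschick}. The use of small energy to obtain compactness on an orbifold goes back to Fintushel-Stern \cite{FS}. A different inequality between Yang-Mills energy and the Yamabe constant, which involves the Weyl tensor, appears in \cite{GKS}. For other uses of the connections on $\Lambda^\pm$ in stability questions, see \cite{FKS,BO}.

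The lower bound for $p\ge r+q$ is obtained by smoothing edge-cone Einstein metrics of the kind studied in \cite{AL}. The idea that such metrics should bound Yamabe invariants from below is due to Akutagawa and Mondello (compare \cite{Mondello,AM}). An analogous smoothing for scalar curvature is given in \cite{LM}.

\section{Self-dual Einstein metrics}

Elliptic theory, Hodge theory and the slice theorem for connections will be used on orbifolds without further comment, since the usual proofs apply equivariantly in charts. Write $\kappa=\kappa(M)$.

\subsection{Harmonic spinors}
Let $V$ be an oriented Euclidean orbifold bundle isomorphic to $\Lambda^-$. This condition does not depend on the metric on $M$. Identifying $\mathfrak{so}(V)$ with $V$, regard the curvature of a metric connection $A$ as a map $F=F^+\oplus F^-:\Lambda^+\oplus\Lambda^-\to V$. The identification is scaled so that $F^-=W^-+R/12$ for the Levi-Civita connection on $\Lambda^-$. With Hilbert-Schmidt norms, the Chern-Weil formula reads
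\begin{align}\label{CW}
\int_M(|F^-|^2-|F^+|^2)\,dV=8\pi^2\kappa .
\end{align}
An instanton is a connection with $F^+=0$. The Levi-Civita connection on $\Lambda^-$ is an instanton if and only if the metric is Einstein \cite{AHS}.

\begin{proposition}\label{key}
Suppose that $b_1(M)=0$, that $\Yo(M,[g])>0$, and that $A$ is an instanton on $V$ with respect to $[g]$. Then some $\hat g\in[g]$ satisfies
\begin{align}\label{keyineq}
\Yo(M,[g])^2\le\int_M R_{\hat g}^2\,dV_{\hat g}\le384\pi^2\kappa .
\end{align}
If the second inequality is an equality, then $\hat g$ is self-dual Einstein, and $A$ is isomorphic to its Levi-Civita connection on $\Lambda^-$.
\end{proposition}

\begin{proof}
Identify $V$ with $\Lambda^-_g$. The spinor bundles $S^\pm$ may exist only locally, but $S^\pm\otimes S^-$ are globally defined, with real forms $\Lambda^1$ and $\RR\oplus\Lambda^-$. Use the Levi-Civita connection on the first factor and the local lift of $A$ on the second. This gives a twisted Dirac operator
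\begin{align*}
D_A:\Gamma(\RR\oplus\Lambda^-)\to\Gamma(\Lambda^1).
\end{align*}
Up to normalization and terms of order zero, $D_A$ is $d+d^*$. Its index is therefore $1+b^--b_1>0$, and there is a nonzero $\psi$ with $D_A\psi=0$.

Identify a fiber of $\RR\oplus\Lambda^-$ with the quaternions, so that $\Lambda^-$ acts by imaginary quaternions on the left and $V$ acts on the right. If $e_1,e_2,e_3$ is an orthonormal basis of $\Lambda^-$, the Lichnerowicz formula is
\begin{align}\label{Lich}
D_A^*D_A=\nabla^*\nabla+\frac R4-\mathcal F,\qquad \mathcal F\psi=-\sum_a e_a\,\psi\,F^-(e_a).
\end{align}
The constant in $\mathcal F$ can be checked on the Levi-Civita connection, for which $\psi=1$ is parallel and $\operatorname{tr}F^-=R/4$. Where $\psi\ne0$, the map $O_\psi(e)=\psi^{-1}e\psi$ is an oriented isometry $\Lambda^-\to V$, and
\begin{align}\label{CS}
\langle\mathcal F\psi,\psi\rangle=|\psi|^2\langle F^-,O_\psi\rangle\le\sqrt3\,|F^-|\,|\psi|^2 .
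\end{align}

Since the conformal Laplacian is positive, the equation
\begin{align*}
-6\Delta u+R_gu=|\psi|^2
\end{align*}
has a smooth solution, and $u>0$ by the maximum principle. Put $\hat g=u^2g$ and $\hat\psi=u^{-3/2}\psi$, leaving $V$ and $A$ unchanged. By conformal covariance, $\hat\psi$ is harmonic for $\hat g$. By the choice of $u$,
\begin{align*}
R_{\hat g}=u^{-3}|\psi|^2=|\hat\psi|^2 .
\end{align*}
Now apply \eqref{Lich}, \eqref{CS} and \eqref{CW} in the metric $\hat g$. This gives
\begin{align*}
\|\nabla\hat\psi\|_2^2+\frac14\|R_{\hat g}\|_2^2\le\sqrt3\int_M|F^-|R_{\hat g}\,dV_{\hat g}\le\sqrt{24\pi^2\kappa}\;\|R_{\hat g}\|_2,
\end{align*}
which proves the second inequality in \eqref{keyineq}. The first follows from $\mathcal E(\hat g)\le\|R_{\hat g}\|_2$.

In the case of equality, $\hat\psi$ is parallel. Then $O_{\hat\psi}$ identifies $A$ with the Levi-Civita connection of $\hat g$, so $\hat g$ is Einstein. Equality in \eqref{CS} says that $W^-+R_{\hat g}/12$ is a multiple of the identity, so $W^-=0$.
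\end{proof}

\subsection{The Einstein conformal class}
For the rest of this section, $(M,g_0)$ is as in Theorem~\ref{general}, scaled so that $Ric=3g_0$. Let $A_0$ be the Levi-Civita connection on $V=\Lambda^-_{g_0}$. By \eqref{kappa},
\begin{align}\label{vol0}
\Vol(g_0)=\frac{8\pi^2}3\kappa=\kappa\Vol(S^4).
\end{align}
The Bochner formulas show that $b_1(M)=0$. They also show that $g_0$ has no nonzero anti-self-dual harmonic $2$-form, even with coefficients in a flat Euclidean line bundle.

For any orbifold metric with $Ric\ge3g$, the Sobolev inequality of Ilias \cite{Ilias} states that $\Vol(g)^{1/2}\|u\|_4^2\le\frac12\|\nabla u\|_2^2+\|u\|_2^2$. The proof in \cite[Section 6]{BV} applies to orbifolds unchanged. Namely, for $2<m<4$ a minimizer of $(\|\nabla u\|_2^2+\frac4{m-2}\|u\|_2^2)/\|u\|_m^2$ exists and is smooth and positive, an integrated Bochner identity shows that it is constant, and one lets $m\to4$. Since $R\ge12$, it follows that
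\begin{align}\label{Ilias}
Ric\ge3g\quad\Longrightarrow\quad \Yo(M,[g])\ge12\Vol(g)^{1/2}.
\end{align}
In particular,
\begin{align}\label{Y0}
\Yo(M,[g_0])=\mathcal E(g_0)=8\pi\sqrt{6\kappa}.
\end{align}

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item[(i)] $0<\kappa<1/N$.
\item[(ii)] The first nonzero eigenvalue of $-\Delta_{g_0}$ is greater than $4$.
\item[(iii)] Every $\hat g\in[g_0]$ satisfies $\int_M R_{\hat g}^2\,dV_{\hat g}\ge384\pi^2\kappa$, with equality only for constant multiples of $g_0$.
\item[(iv)] Every instanton on $V$ with respect to $[g_0]$ is gauge equivalent to $A_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bishop's inequality for orbifolds \cite{Borzellino} gives $\Vol(g_0)\le\Vol(S^4)/N$, with equality only in constant curvature. Together with \eqref{vol0}, this proves (i).

Next, any function $v$ whose Hessian is pure trace is constant. Indeed, taking a divergence shows that $\Delta v+4v$ is constant, so after subtracting a constant, $\nabla^2v=-vg_0$. The Ricci identity gives $W(\cdot,\cdot,\cdot,\nabla v)=0$, which in dimension four forces $W=0$ wherever $\nabla v\neq0$. If $v\not\equiv0$, then $|\nabla v|^2+v^2$ is a positive constant, so the critical points of $v$ are nondegenerate. Then $W\equiv0$, contrary to hypothesis.

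Part (ii) now follows from the equality case of Lichnerowicz's eigenvalue estimate. The inequality in (iii) is \eqref{kappa} with $W^-=0$. If equality holds, then $\hat g=v^{-2}g_0$ is Einstein, so $\nabla^2v$ is pure trace and $v$ is constant.

For (iv), apply Proposition~\ref{key} to the given instanton. By (iii), the second inequality of \eqref{keyineq} is an equality and $\hat g$ is a constant multiple of $g_0$. Hence the instanton is isomorphic to $A_0$.
\end{proof}

Here and below, the gauge group consists of all oriented isometries of $V$ covering the identity.

\begin{lemma}\label{irred}
For any metric on $M$, every instanton on $V$ has trivial stabilizer in the gauge group.
\end{lemma}

\begin{proof}
The axis of a nontrivial parallel rotation is a parallel line subbundle $\ell\subset V$. The curvature is then a closed $\ell$-valued $2$-form $\alpha$, and $\int_M\alpha\wedge\alpha=-8\pi^2\kappa<0$ by \eqref{CW}. But the $g_0$-harmonic representative of $[\alpha]$ is self-dual, so this integral is nonnegative.
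\end{proof}

Let $H^1=\ker(d_{A_0}^*\oplus d_{A_0}^+)$, and let $H^2$ be the kernel of $d_{A_0}^*$ on $\Omega^+(V)$. By Lemma~\ref{irred}, $A_0$ has no nonzero parallel section, so $d(M)=\dim H^1-\dim H^2$.

\begin{lemma}\label{cohom}
The following hold.
\begin{enumerate}
\item[(i)] $H^1=0$, and therefore $d(M)=-\dim H^2$.
\item[(ii)] Under $\Lambda^+\otimes\Lambda^-\cong S^2_0T^*M$, each $h\in H^2$ is transverse-traceless and satisfies $\nabla^*\nabla h-2\mathring Rh=-2h$.
\item[(iii)] If $[g_0]$ contains a K\"ahler metric with $R>0$ compatible with the orientation, then $H^2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $H^1$ is the kernel of the Dirac operator on $S^-$ twisted by $S^+\otimes\mathrm{Sym}^2S^-$. The curvature of $S^+$ is self-dual, so it does not enter the Lichnerowicz formula. Since $F^-$ is the identity, the remaining curvature term $\mathcal F$ is a difference of Casimir operators. On the summand $\mathrm{Sym}^{2j}S^-$ of $S^-\otimes\mathrm{Sym}^{2l}S^-$ it equals
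\begin{align*}
2\big(l(l+1)+\tfrac34-j(j+1)\big),
\end{align*}
in agreement with \eqref{Lich} when $l=\frac12$. For $l=1$ the values are $-2$ and $4$. As $R/4=3$, the Dirac Laplacian is $\nabla^*\nabla+5$ on $S^+\otimes\mathrm{Sym}^3S^-$, and $\nabla^*\nabla-1$ on $S^+\otimes S^-$.

An element of $H^1$ is thus a $1$-form $\vartheta$ with $\nabla^*\nabla\vartheta=\vartheta$, that is, $(dd^*+d^*d)\vartheta=4\vartheta$. By Lemma~\ref{basic}(ii), $d^*\vartheta=0$. Then
\begin{align*}
0\le\frac12\int_M|\nabla_i\vartheta_j+\nabla_j\vartheta_i|^2=\int_M(|\nabla\vartheta|^2-3|\vartheta|^2)=-2\int_M|\vartheta|^2,
\end{align*}
so $\vartheta=0$.

(ii) The divergence of $h$ is a multiple of the $S^+\otimes S^-$ component of $d_{A_0}^*h$, so it vanishes. Anti-self-dual curvature does not contribute to the Weitzenb\"ock formula on $\Omega^+(V)$. Hence
\begin{align}\label{W2}
\nabla^*\nabla h+\Big(\frac R3-2W^+\Big)h=0,
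\end{align}
with $W^+$ acting on the factor $\Lambda^+$. For an Einstein metric, $\mathring R=W^++W^--R/12$ on $\Lambda^+\otimes\Lambda^-$. Therefore $\nabla^*\nabla h-2\mathring Rh=-\frac R6h=-2h$.

(iii) The space $H^2$ consists of the $d_{A_0}$-closed self-dual forms, so it is conformally invariant. Thus \eqref{W2} also holds with respect to the K\"ahler metric, with the connection $A_0$ on $V$. For that metric, $R/3-2W^+$ is zero on the K\"ahler form $\omega$ and is $R/2>0$ on its orthogonal complement. It follows that $h=\omega\otimes e$ with $e$ parallel, so $h=0$.
\end{proof}

\subsection{Existence of instantons}

\begin{proposition}\label{exist}
If $d(M)=0$, then $V$ carries an instanton with respect to every metric $g$ on $M$.
\end{proposition}

\begin{proof}
Let $g_t=(1-t)g_0+tg$ for $0\le t\le1$, and let $Z$ be the space of pairs $(t,[A])$ with $A$ an instanton for $g_t$.

The first step is to show that $Z$ is compact. Let $(t_i,A_i)$ be a sequence in $Z$, and suppose that $\max|F_{A_i}|\to\infty$. Pass to a subsequence so that the $t_i$ converge and the maximum points converge to some $x$. In a chart at $x$, the lifted connections have energy $\int|F|^2\le 8\pi^2\kappa|\Gamma_x|<8\pi^2$, by \eqref{CW} and Lemma~\ref{basic}(i). Rescale at the maximum points. Uhlenbeck's compactness and removable singularity theorems \cite[Section 4.4]{DK} give a nonflat $\mathrm{SO}(3)$ instanton on $S^4$ with energy less than $8\pi^2$. This is impossible, because $p_1$ is divisible by $4$ on $S^4$.

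So the curvatures are uniformly bounded, and by elliptic estimates so are all their covariant derivatives. Cover $M$ by finitely many charts, and use in each the radial gauge from the origin, which is equivariant. The connection matrices and transition functions are then bounded in $C^\infty$. The patching argument of \cite[Section 4.4]{DK}, with invariant cutoff functions, gives a subsequence which converges smoothly modulo gauge.

Now let $\mathcal B^*$ be the Hilbert manifold of gauge classes of $L^2_4$ connections with trivial stabilizer. By Lemma~\ref{irred}, $Z$ is the zero set in $[0,1]\times\mathcal B^*$ of the section $s(t,[A])=F_A^{+,g_t}$ of a Hilbert bundle. Along $Z$, the derivative of $s$ in the $\mathcal B^*$ direction is Fredholm of index $d(M)=0$. By Lemmas~\ref{basic}(iv) and~\ref{cohom}(i), the only zero with $t=0$ is $[A_0]$, and there this derivative is invertible.

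Suppose that there is no zero with $t=1$. Since $Z$ is compact, there are smooth sections $s_1,\dots,s_m$, vanishing near $t=0$ and $t=1$, which span the cokernel of the derivative of $s$ at every point of $Z$. Near $Z\times\{0\}$, the zero set of $s+\sum y_is_i$ in $[0,1]\times\mathcal B^*\times\RR^m$ is then an $(m+1)$-manifold. Its boundary consists of the points $(0,[A_0],y)$. Choose a compact neighborhood of $Z\times\{0\}$ in this manifold. On its frontier, $|y|$ is bounded away from zero. By Sard's theorem, its fiber over a generic small $y$ is a compact $1$-manifold with exactly one boundary point. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{general}$]
Assume (c). By Propositions~\ref{exist} and~\ref{key}, every conformal class satisfies $\Yo(M,[g])\le8\pi\sqrt{6\kappa}$, with equality only if it contains a self-dual Einstein metric. Together with \eqref{Y0}, this proves (a) and the statement about maximizers. Lemma~\ref{cohom} shows that (b) implies (c), and that the K\"ahler hypothesis implies (c).

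It remains to show that (a) implies (b). The argument is the one used for manifolds in \cite{BWZ}. Suppose that $h$ is transverse-traceless with $\int\langle\nabla^*\nabla h-2\mathring Rh,h\rangle<0$, and put $g_t=g_0+th$. Then $R_{g_t}=12+O(t^2)$. By \cite[Theorem 4.60]{Besse}, there is $c>0$ with $\mathcal E(g_t)\ge\mathcal E(g_0)+ct^2$ for small $t$.

By Lemma~\ref{basic}(i), $\Yo(M,[g_t])\le\mathcal E(g_t)$ stays below $8\pi\sqrt{6/N}$ by a fixed amount. Hence $[g_t]$ contains a minimizer $u_t^2g_t$ of unit volume, by \cite[Theorem 3.1]{Akutagawa} for isolated singularities and \cite{ACM} in general. The $u_t$ are uniformly bounded as $t\to0$. Otherwise, rescaling in a chart would give a positive solution of $-6\Delta u=Yu^3$ on $\RR^4$ with $\int u^4\le N$ and $Y\sqrt N<8\pi\sqrt6$, contradicting the Euclidean Sobolev inequality. So the $u_t$ subconverge smoothly to minimizers for $g_0$, which are constant by Lemma~\ref{basic}(iii).

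After scaling, $u_t=1+\varphi_t$, where $\varphi_t$ has mean zero and tends to zero smoothly. Expanding the quotient gives
\begin{align*}
\Vol(g_t)^{1/2}\big(\mathcal E(u_t^2g_t)-\mathcal E(g_t)\big)\ge6\|\nabla\varphi_t\|_2^2-(24+o(1))\|\varphi_t\|_2^2-Ct^2\|\varphi_t\|_2 .
\end{align*}
By Lemma~\ref{basic}(ii), the right-hand side is at least $-C't^4$. Thus $\Yo(M,[g_t])>\mathcal E(g_0)$ for small $t\neq0$, and (a) fails.
\end{proof}

\section{Orbifold Yamabe invariants}

\subsection{Weighted projective spaces}
Let $M=\CP^2_{(r,q,p)}$. By the Euler sequence, the total Chern class is $(1+rx)(1+qx)(1+px)$, where $\int_Mx^2=1/(rqp)$. Consequently
\begin{align*}
\chi_{\mathrm{orb}}=\frac1r+\frac1q+\frac1p,\qquad 3\tau_{\mathrm{orb}}=\frac{r^2+q^2+p^2}{rqp},
\end{align*}
as in \cite{V}, and $\kappa(M)$ is the symmetric function
\begin{align}\label{kw}
\kappa(r,q,p)=\frac1p-\frac{(r+q-p)^2}{4rqp}.
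\end{align}
The case $p<r+q$ of Theorem~\ref{main} will follow from Theorem~\ref{general}. The other case requires the following construction.

\begin{proposition}\label{ricci}
If $p\ge r+q$, then $M$ carries metrics with $Ric\ge3g$ and volume arbitrarily close to $\Vol(S^4)/p$.
\end{proposition}

\begin{proof}
\emph{Step 1: edge-cone Einstein metrics.} Let $w=(w_0,w_1,w_2)$ be positive rational numbers, each less than the sum of the other two. Let $\xi_w$ be the vector field on $S^5$ which rotates $z_j$ with speed $w_j$. Its orbit space is a weighted projective space which carries the self-dual Einstein metric described in the introduction. Normalize this metric by $Ric=3g$, and let $h_w$ be its pullback to $S^5$. This is a $T^3$-invariant tensor with kernel $\RR\xi_w$. If $\eta_w$ is a $T^3$-invariant $1$-form with $\eta_w(\xi_w)=1$, then
\begin{align}\label{volw}
\frac1{2\pi}\int_{S^5}\eta_w\wedge dV_{h_w}=\kappa(w)\Vol(S^4).
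\end{align}
Indeed, for a primitive integer vector $w$ this is \eqref{vol0}, and both sides are homogeneous of degree $-1$ in $w$.

Choose a rational $\beta$ with $q-r<\beta p<r+q$, so that $0<\beta<1$, and take $w=(r,q,\beta p)$. Write $z_2=\rho e^{i\theta}$. The map
\begin{align*}
\Phi(z_0,z_1,\rho e^{i\theta})=(z_0,z_1,\rho e^{i\beta\theta})
\end{align*}
is locally defined on $\{z_2\neq0\}$, and it takes $\xi_{(r,q,p)}$ to $\xi_w$. Its branches differ by elements of $T^3$. Therefore $\Phi^*h_w$ defines an orbifold metric $g_\beta$ with $Ric=3g_\beta$ on $M\setminus C$, where $C=\{z_2=0\}$. Pulling back an invariant $5$-form by $\Phi$ multiplies it by $\beta$. So by \eqref{volw} and \eqref{kw},
\begin{align}\label{volbeta}
\frac{\Vol(g_\beta)}{\Vol(S^4)}=\beta\,\kappa(r,q,\beta p)=\frac1p-\frac{(r+q-\beta p)^2}{4rqp}.
\end{align}
This tends to $1/p$ as $\beta p\to r+q$. It thus suffices to fix $\beta$ and to find, for each $\delta>0$, a smooth orbifold metric on $M$ with $Ric\ge(3-\delta)g$ and volume at least $\Vol(g_\beta)$.

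\emph{Step 2: the metric near $C$.} The slices $\{z_0>0\}$ and $\{z_1>0\}$ of $S^5$ are orbifold charts which cover $C$, and $\Phi$ preserves them. On either one, $h_w$ restricts to a smooth metric $h$ with Killing field $K=\partial_\theta$. Let $\sigma=|K|_h$, and write
\begin{align*}
h=\bar g+\sigma^2(d\theta+\alpha)^2,\qquad g_\beta=\bar g+\sigma^2\eta^2,\qquad \eta=\beta\,d\theta+\alpha,
\end{align*}
where $\bar g$ and $\alpha$ are invariant and annihilate $K$. The objects $\bar g$, $\sigma$ and $\eta$ are determined by $g_\beta$ and $K$, so they do not depend on the chart.

The forms $\alpha$ and $\sigma^2d\theta$ are smooth across $\rho=0$. To see this, let $y=(y_1,y_2)$ be the remaining coordinates. By rotational invariance, $h$ is the sum of $a\,(d\rho^2+\rho^2d\theta^2)$ and a quadratic form in $\rho\,d\rho$, $\rho^2d\theta$, $dy_1$, $dy_2$. All coefficients are smooth in $(\rho^2,y)$, and $a>0$ near $\rho=0$. Hence $h(K,\cdot)=\rho^2(a\,d\theta+\gamma)$, where $\gamma$ is a smooth $1$-form and $\gamma(K)=a'\rho^2$ with $a'$ smooth. This gives
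\begin{align*}
\sigma^2=\rho^2(a+a'\rho^2),\qquad \alpha=\frac{\gamma-a'\rho^2d\theta}{a+a'\rho^2},
\end{align*}
and the claim follows. In particular, $\Omega=d\eta=d\alpha$ and $d\sigma$ are bounded near $C$. So is $\bar\nabla^2\sigma/\sigma$, because for a horizontal unit vector $X$ the sectional curvature of $h$ on the plane of $X$ and $K$ is $-\bar\nabla^2\sigma(X,X)/\sigma+\frac14\sigma^2|\iota_X\Omega|^2$.

\emph{Step 3: a profile function.} For each $0<\epsilon\le\frac12$, there is a smooth function $\phi$ on $(0,\infty)$ with $\phi(\sigma)=\sigma/\beta$ near $0$, with $\phi(\sigma)=\sigma$ for $\sigma\ge\epsilon$, and with
\begin{align}\label{phi}
\sigma\le\phi\le\frac\sigma\beta,\qquad\Big|\frac{\sigma\phi'}\phi-1\Big|\le\epsilon,\qquad\frac{\phi''}\phi\le\epsilon.
\end{align}
To construct it, put $\phi(\sigma)=\sigma\exp\big(\int_{\log\sigma}^\infty b\big)$. Then
\begin{align*}
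\frac{\sigma\phi'}\phi=1-b,\qquad\frac{\sigma^2\phi''}\phi=-b'-b(1-b),
\end{align*}
with $b$ evaluated at $t=\log\sigma$. Choose a smooth $b_1:\RR\to[0,\epsilon]$ which vanishes for $t\ll0$, is a multiple of $e^{-t/2}$ for $t\gg0$, and satisfies $b_1'\ge-b_1/2$ and $\int b_1>\log(1/\beta)$. Let $\chi$ be a cutoff function equal to $1$ for $t\le\log\epsilon-1$ and to $0$ for $t\ge\log\epsilon$. For large $T$, take $b(t)=c\,\chi(t)\,b_1(t+T)$, with $c\in(0,1]$ chosen so that $\int b=\log(1/\beta)$. For $t\le\log\epsilon-1$ one has $\phi''\le0$. On $[\log\epsilon-1,\log\epsilon]$, both $b$ and $b'$ tend to zero as $T\to\infty$. So \eqref{phi} holds for large $T$.

\emph{Step 4: smoothing.} For small $\epsilon$, replace $g_\beta$ on the tubular neighborhood $\{\sigma\le\epsilon\}$ of $C$ by
\begin{align*}
\tilde g=\bar g+\phi(\sigma)^2\eta^2 .
\end{align*}
Close to $C$ this equals
\begin{align*}
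\bar g+\sigma^2(d\theta+\beta^{-1}\alpha)^2=h+2(\beta^{-1}-1)(\sigma^2d\theta)\,\alpha+(\beta^{-2}-1)\sigma^2\alpha^2 .
\end{align*}
By Step 2, $\tilde g$ is a smooth orbifold metric on $M$. Since $\phi\ge\sigma$, its volume is at least $\Vol(g_\beta)$.

For a metric $\bar g+f^2\eta^2$, with unit vertical vector $U$ and orthonormal horizontal indices, the Ricci tensor is
\begin{align*}
Ric_{UU}&=-\frac{\bar\Delta f}f+\frac{f^2}4\Omega_{ij}\Omega_{ij},\qquad
Ric_{Ui}=\frac f2\bar\nabla_j\Omega_{ij}+\frac32\Omega_{ij}f_j,\\
Ric_{ij}&=\overline{Ric}_{ij}-\frac{\bar\nabla_i\bar\nabla_jf}f-\frac{f^2}2\Omega_{il}\Omega_{jl}.
\end{align*}
Compare $f=\phi(\sigma)$ with $f=\sigma$, for which the metric is Einstein. With $\lambda=\sigma\phi'/\phi$, the Ricci tensor of $\tilde g$ is
\begin{align*}
\widetilde{Ric}_{UU}&=3+(1-\lambda)\frac{\bar\Delta\sigma}\sigma-\frac{\phi''}\phi|d\sigma|^2+\frac{\phi^2-\sigma^2}4\Omega_{ij}\Omega_{ij},\\
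\widetilde{Ric}_{Ui}&=\frac{3\phi}{2\sigma}(\lambda-1)\,\Omega_{ij}\sigma_j,\\
\widetilde{Ric}_{ij}&=3\delta_{ij}+(1-\lambda)\frac{\bar\nabla_i\bar\nabla_j\sigma}\sigma-\frac{\phi''}\phi\sigma_i\sigma_j-\frac{\phi^2-\sigma^2}2\Omega_{il}\Omega_{jl}.
\end{align*}
By Step 2 and \eqref{phi}, $\widetilde{Ric}\ge(3-C_\beta\epsilon)\tilde g$, where $C_\beta$ does not depend on $\epsilon$. This is what was required in Step 1.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
If $p<r+q$, the self-dual Einstein metric is conformal to a K\"ahler metric with $R>0$. It has $W^+\not\equiv0$ because $\tau_{\mathrm{orb}}>0$. So Theorem~\ref{general} applies, and \eqref{kw} gives the value. If $p\ge r+q$, then Proposition~\ref{ricci} and \eqref{Ilias} give
\begin{align*}
\Yo(M)\ge12\Big(\frac{8\pi^2}{3p}\Big)^{1/2}=\frac{8\pi\sqrt6}{\sqrt p},
\end{align*}
and \eqref{elem} is the reverse inequality.
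\end{proof}

\begin{proof}[Proof of Theorem $\ref{volume}$]
The upper bound is \eqref{Ilias}. It is attained by the Einstein metric if $p<r+q$, and it is approached by the metrics of Proposition~\ref{ricci} otherwise.
\end{proof}

\subsection{Hitchin's orbifolds and toric orbifolds}
In both cases the index $d(M)$ is computed from fixed point data. The computation uses the following fact: where there is a compatible almost complex structure, the complex $\Omega^0\to\Omega^1\to\Omega^+$ has the same symbol class as the Dolbeault complex, regarded as a real complex.

\begin{proof}[Proof of Theorem $\ref{examples}$]
The singular surface $\Sigma=\RP^2$ of $\mathcal O_k$ has Euler characteristic $1$ and normal Euler number $-2$ \cite{AL,LV}. The formulas of \cite[Section 2]{AL} give
\begin{align*}
\chi_{\mathrm{orb}}=1+\frac1k,\qquad\tau_{\mathrm{orb}}=\frac23\Big(1-\frac1{k^2}\Big),\qquad\kappa=\frac{k+1}{2k^2}.
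\end{align*}
In particular, $W^+\not\equiv0$. By Kawasaki's index theorem \cite{Kawasaki}, $-d(\mathcal O_k)$ is the sum of an integral over $\mathcal O_k$ and a contribution from $\Sigma$. The integral is
\begin{align}\label{bulk}
\frac32(\chi_{\mathrm{orb}}+\tau_{\mathrm{orb}})-8\kappa=\frac52-\frac5{2k}-\frac5{k^2}.
\end{align}

To find the other term, orient $\Sigma$ locally. Let $t$ and $n$ be the Euler forms of its tangent and normal bundles $T$ and $\nu$ in the orbifold charts, so that $\int_\Sigma t=1$ and $\int_\Sigma n=-2/k$. Along $\Sigma$ one has $\Lambda^-\otimes\CC=\CC\oplus\nu T^{-1}\oplus\nu^{-1}T$. The rotation of $\nu$ by $\zeta=e^{i\theta}$ therefore contributes the degree two part of
\begin{align*}
2\,\mathrm{Re}\,\frac{(1+\zeta e^{n-t}+\zeta^{-1}e^{t-n})(1+t/2)}{1-\zeta^{-1}e^{-n}},
\end{align*}
which is
\begin{align*}
\frac12(1+2\cos\theta)\Big(t+\frac n{\sin^2(\theta/2)}\Big)+2(1+\cos\theta)(n-t).
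\end{align*}
Sum over $\theta=2\pi j/k$ for $0<j<k$, using $\sum\cos\theta=-1$ and $\sum\sin^{-2}(\theta/2)=(k^2-1)/3$, and divide by $k$. The contribution of $\Sigma$ is
\begin{align*}
\frac1{2k}\int_\Sigma\big((5-3k)\,t+(k^2-5)\,n\big)=-\frac52+\frac5{2k}+\frac5{k^2}.
\end{align*}
This cancels \eqref{bulk}. Hence $d(\mathcal O_k)=0$, and the first assertion follows from Theorem~\ref{general}.

Now suppose that $T^2$ acts effectively on $(M,g_0)$ by isometries. By Lemmas~\ref{irred} and~\ref{cohom}(i), the character of $H^2$ is the equivariant index of $\Omega^0(V)\to\Omega^1(V)\to\Omega^+(V)$. By the orbifold fixed point formula \cite{Vergne}, this is a sum over the fixed points $x$, which are isolated. Let $t_1,t_2$ be the characters of the lifted torus on the tangent space $\CC^2$ at $x$, chosen compatibly with the orientation. The term at $x$ is the $\Gamma_x$-average of
\begin{align*}
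\Big(1+\frac{t_1}{t_2}+\frac{t_2}{t_1}\Big)\frac{1+t_1t_2}{(1-t_1)(1-t_2)}.
\end{align*}
Fix a generic vector in the Lie algebra of $T^2$, and expand each denominator in powers of the characters whose weights are positive on this vector. Averaging over $\Gamma_x$ does not change the constant term. That term is $1$ if the weights of $t_1,t_2$ have the same sign, and $-2$ if they have opposite signs.

Let $n_+$ and $n_-$ be the numbers of fixed points of these two types. For the untwisted complex the constant terms are $1$ and $0$, so $n_+=1-b_1+b^+=1+b_2$. Reversing the orientation gives $n_-=1-b_1+b^-=1$. The invariant part of $H^2$ therefore has dimension
\begin{align*}
n_+-2n_-=b_2-1 .
\end{align*}
If $b_2\ge2$, then $d(M)<0$, and the second assertion follows from Theorem~\ref{general}.
\end{proof}

\begin{remark}
For $p>r+q$, the proof of Theorem~\ref{main} gives only a maximizing sequence of conformal classes. It does not decide whether the supremum is attained, for instance by the Bochner-K\"ahler class.
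\end{remark}

\begin{thebibliography}{99}
\bibitem{Akutagawa} K. Akutagawa, \emph{Computations of the orbifold Yamabe invariant}, Math. Z. 271 (2012).
\bibitem{AB} K. Akutagawa and B. Botvinnik, \emph{The Yamabe invariants of orbifolds and cylindrical manifolds, and $L^2$-harmonic spinors}, J. Reine Angew. Math. 574 (2004).
\bibitem{ACM} K. Akutagawa, G. Carron and R. Mazzeo, \emph{The Yamabe problem on stratified spaces}, Geom. Funct. Anal. 24 (2014).
\bibitem{AM} K. Akutagawa and I. Mondello, \emph{Non-existence of Yamabe minimizers on singular spheres}, arXiv:1909.09367.
\bibitem{AHS} M. Atiyah, N. Hitchin and I. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London A 362 (1978).
\bibitem{AL} M. Atiyah and C. LeBrun, \emph{Curvature, cones and characteristic numbers}, Math. Proc. Cambridge Philos. Soc. 155 (2013).
\bibitem{Besse} A. Besse, \emph{Einstein manifolds}, Springer, 1987.
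\bibitem{BV} M.-F. Bidaut-V\'eron and L. V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991).
\bibitem{BO} O. Biquard and T. Ozuch, \emph{Instability of conformally K\"ahler, Einstein metrics}, preprint, 2023.
\bibitem{BWZ} C. B\"ohm, M. Wang and W. Ziller, \emph{A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. 14 (2004).
\bibitem{Borzellino} J. Borzellino, \emph{Orbifolds of maximal diameter}, Indiana Univ. Math. J. 42 (1993).
\bibitem{BGMR} C. Boyer, K. Galicki, B. Mann and E. Rees, \emph{Compact $3$-Sasakian $7$-manifolds with arbitrary second Betti number}, Invent. Math. 131 (1998).
\bibitem{BN} H. Bray and A. Neves, \emph{Classification of prime $3$-manifolds with $\sigma$-invariant greater than $\RP^3$}, Ann. of Math. 159 (2004).
\bibitem{Bryant} R. Bryant, \emph{Bochner-K\"ahler metrics}, J. Amer. Math. Soc. 14 (2001).
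\bibitem{DG} L. David and P. Gauduchon, \emph{The Bochner-flat geometry of weighted projective spaces}, CRM Proc. Lecture Notes 40 (2006).
\bibitem{Derdzinski} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983).
\bibitem{DK} S. Donaldson and P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford, 1990.
\bibitem{FKS} J. Fine, K. Krasnov and M. Singer, \emph{Local rigidity of Einstein $4$-manifolds satisfying a chiral curvature condition}, Math. Ann. 379 (2021).
\bibitem{FS} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).
\bibitem{GalickiLawson} K. Galicki and H. B. Lawson, \emph{Quaternionic reduction and quaternionic orbifolds}, Math. Ann. 282 (1988).
\bibitem{GKS} M. Gursky, C. Kelleher and J. Streets, \emph{A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. 361 (2018).
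\bibitem{GL} M. Gursky and C. LeBrun, \emph{Yamabe invariants and $\mathrm{Spin}^c$ structures}, Geom. Funct. Anal. 8 (1998).
\bibitem{Hitchin} N. Hitchin, \emph{A new family of Einstein metrics}, in: Manifolds and geometry (Pisa, 1993), Cambridge, 1996.
\bibitem{Ilias} S. Ilias, \emph{Constantes explicites pour les in\'egalit\'es de Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier 33 (1983).
\bibitem{Kawasaki} T. Kawasaki, \emph{The index of elliptic operators over $V$-manifolds}, Nagoya Math. J. 84 (1981).
\bibitem{Kotschick} D. Kotschick, \emph{$\mathrm{SO}(3)$-invariants for $4$-manifolds with $b_2^+=1$}, Proc. London Math. Soc. 63 (1991).
\bibitem{LeBrun} C. LeBrun, \emph{Yamabe constants and the perturbed Seiberg-Witten equations}, Comm. Anal. Geom. 5 (1997).
\bibitem{LM} C. Li and C. Mantoulidis, \emph{Positive scalar curvature with skeleton singularities}, Math. Ann. 374 (2019).
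\bibitem{LV} M. Lock and J. Viaclovsky, \emph{An index theorem for anti-self-dual orbifold-cone metrics}, Adv. Math. 248 (2013).
\bibitem{Loren} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e-Einstein compactness}, arXiv:2610.18793.
\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e-Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.
\bibitem{Mondello} I. Mondello, \emph{The local Yamabe constant of Einstein stratified spaces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).
\bibitem{Vergne} M. Vergne, \emph{Equivariant index formulas for orbifolds}, Duke Math. J. 82 (1996).
\bibitem{V} J. Viaclovsky, \emph{Einstein metrics and Yamabe invariants of weighted projective spaces}, Tohoku Math. J. 65 (2013); arXiv:1206.1285.
\end{thebibliography}

\end{document}
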